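\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\D}{\mathbb D}
\newcommand{\W}{\mathscr W}
\newcommand{\E}{\mathsf E}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\GL}{\mathrm{GL}_+}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Smoothness of Neo-Hookean Minimizers]{Smoothness of Planar Neo-Hookean Minimizers\\ for All Exponents $p>2$}
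\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The energy $\int |Dh|^p+(\det Dh)^{-q}$ is a basic model of hyperelasticity. An outer variation can make it infinite, so its minimizers come with inner variational equations but with no Euler--Lagrange system. We prove that in the plane, for all $p>2$ and $q>0$, every monotone minimizer is a real-analytic diffeomorphism over the open target. In particular, its Jacobian is locally bounded below there, and the Euler--Lagrange system does hold. No regularity beyond finite energy is assumed. The result applies to Ball's displacement problem and to the frictionless problem of Iwaniec, Onninen, Pankka and Radice. The proof rests on two maximum principles and a divergence identity for stored energies of the form $\Phi(|F|^2/2)+H(\det F)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $\X,\Y\subset\R^2$ be domains. We study the \emph{neo-Hookean energy}
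\begin{equation}\label{energy}
\E_\X[h]=\int_\X\Big[\big(a+|Dh|^2\big)^{p/2}+J_h^{-q}\Big]\,dx,\qquad p>2,\quad q>0,\quad a\ge0,
\end{equation}
where $J_h=\det Dh$ and the integrand is $+\infty$ if $J_h\le 0$. The case $a=0$ is the model of \cite{Ball81,IOPR}. The case $a=1$ is its three-dimensional counterpart restricted to plane strain.

Minimizers exist by polyconvexity. However, $h+\varepsilon\varphi$ may have infinite energy for every $\varepsilon\ne0$. Iwaniec and Onninen \cite{IO} present this very energy as their reason for developing a Dirichlet Principle for inner variations, which they then do for the Dirichlet integral. Behind that program stands a question from Ball's list of open problems \cite{Ball02}.

\begin{question}\label{Q}
Is an energy-minimal deformation smooth? Does its Jacobian stay away from zero? Does it solve the Euler--Lagrange system?
\end{question}

\subsection{Main Results}
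We call $h\colon\X\to\Y$ \emph{monotone} if it is a continuous proper surjection with connected fibers. Preimages of connected sets are then connected. Homeomorphisms are examples.

\begin{definition}
A monotone map $h\in\W^{1,p}_{\rm loc}(\X,\R^2)$ of $\X$ onto $\Y$ is \emph{locally energy-minimal} if $\E_\Omega[h]<\infty$ and $\E_\Omega[h]\le\E_\Omega[v]$ whenever $\Omega\Subset\X$ is open and $v\colon\X\to\Y$ is a monotone $\W^{1,p}_{\rm loc}$-map equal to $h$ outside $\Omega$.
\end{definition}

\begin{theorem}[Full Interior Regularity]\label{main}
Let $p>2$, $q>0$ and $a\ge0$. Every locally energy-minimal map is a real-analytic diffeomorphism of $\X$ onto $\Y$ and solves the Euler--Lagrange system of \eqref{energy}. For disks $B'\Subset B\Subset\Y$ we have
\[
|Dh|+J_h^{-1}\le C\qquad\text{on }h^{-1}(B'),
\]
where $C$ depends only on $p,q,a,B,B'$ and a bound for the energy in $h^{-1}(B)$.
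\end{theorem}

Now let $\X,\Y$ be bounded Lipschitz domains admitting a homeomorphism $g\colon\overline\X\to\overline\Y$ of finite energy. The \emph{displacement problem} \cite{Ball81} is to minimize $\E_\X$ among all $\W^{1,p}$-maps equal to $g$ on $\partial\X$. The \emph{frictionless problem} \cite{IOPR} is to minimize it among monotone $\W^{1,p}$-maps of $\overline\X$ onto $\overline\Y$.

\begin{corollary}\label{cor}
Let $h$ be any minimizer of either problem. Then $h^{-1}(\Y)$ is an open subset of $\X$ of full measure, and $h\colon h^{-1}(\Y)\to\Y$ is a real-analytic diffeomorphism solving the Euler--Lagrange system. If $\frac2p+\frac1q\le1$, then $h^{-1}(\Y)=\X$.
\end{corollary}

It is conjectured in \cite{IOPR} that frictionless minimizers are always homeomorphisms. For $p>2$ the corollary leaves only one way for this to fail: a null set of interior points might be pressed against $\partial\Y$. We do not exclude this when $\frac2p+\frac1q>1$. Neither do we treat boundary regularity or exponents $p\le2$.

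\subsection{Earlier Work}
The closest results are those of Bauman, Owen and Phillips \cite{BOP1,BOP2} on the quadratic energy $|F|^2/2+H(\det F)$. They found two maximum principles for smooth solutions, derived a priori estimates under higher integrability assumptions, and proved that $\mathscr C^{1,\beta}$ equilibria are smooth. Bevan \cite{Bevan} gave a conditional H\"older continuity theorem. For \eqref{energy}, injectivity is proved in \cite{IOPR} when $\frac2p+\frac1q\le1$, or under extra integrability of $Dh$.

The partial regularity theory of Evans \cite{Evans} does not cover integrands that blow up at $J=0$. Nor can full regularity follow from polyconvexity alone: Guerra and Tione \cite{GT1} constructed a singular minimizer $\R^2\to\R^6$ of a smooth strongly polyconvex integral. For conformally invariant energies see \cite{GT2}.

\subsection{Two Maximum Principles}
For a $2\times2$ matrix $F$ write $I=|F|^2/2$ and $J=\det F$, so that $I\ge|J|$. Let $\GL=\{J>0\}$. Consider a smooth stored energy $W(F)=\Phi(I)+H(J)$, and put
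\[
\mu=\Phi'(I),\qquad\varpi=H'(J),\qquad P=JH'(J)-H(J).
\]
With $F=Dv$, its Euler--Lagrange operator is
\[
\mathcal Lv=\mu\,\Delta v+F\,\nabla\mu+(\cof F)\nabla\varpi .
\]
Assume that
\begin{equation}\label{struct}
\Phi',\ \Phi'',\ H''>0,\qquad I\Phi''/\Phi'\ \text{ is nondecreasing},\qquad H''\ \text{ is nonincreasing}.
\end{equation}
On the cone $\{I\ge J>0\}$ define $t=t(I,J)\in(0,1)$ by
\begin{equation}\label{deft}
t+\frac1t=\frac1J\Big(2I+\frac\mu{\Phi''}+\frac\mu{H''}\Big),
\end{equation}
and consider the two families of curves
\begin{equation}\label{curves}
(+)\quad d\mu+t\,d\varpi=0,\qquad\qquad(-)\quad t\,d\mu+d\varpi=0 .
\end{equation}
Along each curve $I$ decreases as $J$ increases, so the curve meets the diagonal $I=J$, and does so transversally. Let $Z_\pm(I,J)$ be the common value of $I$ and $J$ at that point. The functions $Z_\pm$ are smooth, $J\le Z_\pm\le I$, and $dZ_\pm$ are positive multiples of the forms in \eqref{curves}.

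\begin{theorem}[Maximum Principles]\label{MP}
Assume \eqref{struct}. Let $v$ be smooth, with $J>0$ and $\mathcal Lv=0$, near the closure of a bounded open set $O$. Then $\max_{\overline O}Z_+=\max_{\partial O}Z_+$ and $\min_{\overline O}Z_-=\min_{\partial O}Z_-$.
\end{theorem}

In the limit $\Phi(I)=I$ the curves become the level lines of $I+P$ and $J$, the two quantities of \cite{BOP1}. In the limit $H=0$ they become the level lines of $I$ and $\mu J$; compare \cite{Uhl,IKO}.

The second tool is a vector field with positive divergence (Section~\ref{sec:div}). Together with a bound on rotation, these tools give an a priori estimate in terms of the energy alone (Section~\ref{sec:apriori}). We then produce smooth diffeomorphisms to which the estimate applies (Sections~\ref{sec:trunc} and \ref{sec:RKC}). Minimizers are not known to be unique, so a duality argument is needed to reach the given one (Section~\ref{sec:proof}).

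\section{A Divergence Identity}\label{sec:div}

Let $v$ be smooth with $J>0$. At a given point rotate both planes so that $F=Dv=\operatorname{diag}(\lambda_1,\lambda_2)$ with $\lambda_1,\lambda_2>0$. Write $\partial=\partial/\partial x_1$ and
\begin{gather*}
\xi=v^1_{11},\qquad\eta=v^2_{12},\qquad\zeta=v^1_{22},\\
s=\lambda_1+\lambda_2,\qquad\omega=\tfrac12(\lambda_1^2-\lambda_2^2),\qquad X=\lambda_1\eta-\lambda_2\xi .
\end{gather*}
The other three second derivatives arise by interchanging the indices $1$ and $2$. The symbol $\sum$ denotes the sum of an expression and its image under this interchange. We have
\begin{gather}
\partial I=\lambda_1\xi+\lambda_2\eta,\qquad\partial J=\lambda_2\xi+\lambda_1\eta,\qquad I\,\partial J-J\,\partial I=\omega X,\label{kin}\\
(\mathcal Lv)^1=\mu(\xi+\zeta)+\lambda_1\partial\mu+\lambda_2\partial\varpi .\label{EL}
\end{gather}
The vector fields $\bU=\nabla I-F^T\Delta v$ and $\bV=\nabla J-(\cof F)^T\Delta v$ satisfy
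\begin{equation}\label{UV}
\begin{aligned}
\bU_1&=\lambda_2\eta-\lambda_1\zeta,&\qquad\dv\bU&=2\sum(\eta^2-\xi\zeta),\\
\bV_1&=\lambda_1\eta-\lambda_2\zeta,&\dv\bV&=2\sum\eta(\xi-\zeta).
\end{aligned}
\end{equation}
If $\alpha=\arg v_z$ is the angle of rotation, then
\[
\bA:=\frac{\bU+\bV}{2(I+J)}=(\partial_2\alpha,-\partial_1\alpha),\qquad\bA_1=\frac{\eta-\zeta}s,\qquad\dv\bA=0 .
\]

\begin{lemma}\label{identity}
Let $\Phi,H$ be convex, $\Phi(0)=0$ and $\mu>0$. Put $e=1-\Phi/(\mu I)\in[0,1]$,
\begin{gather*}
\bB=\tfrac12(1+e)\mu\,\bU+(P-e\mu J)\,\bA,\\
Q=\sum\frac{\mu(\lambda_2\xi^2+s\eta^2+\lambda_1\zeta^2)+\lambda_2H''(\partial J)^2}{s}.
\end{gather*}
Then, with absolute constants $c,C>0$,
\begin{equation}\label{divB}
\dv\bB\ge\tfrac18Q-C|\mathcal Lv|\,|D^2v|,\qquad Q\ge c\,\mu\,\frac JI\,|D^2v|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\partial(e\mu)=\partial\mu-e\mu\,\partial I/I$ and $\partial P=J\partial\varpi$, we find $\dv\bB=\sum(T_0+e\mu T_1)$, where
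\begin{align*}
T_0&=\mu(\eta^2-\xi\zeta)+\bU_1\partial\mu+J(\partial\varpi-\partial\mu)\bA_1,\\
T_1&=\eta^2-\xi\zeta-\frac{\bU_1\partial I}{2I}-\frac{\omega X}{I}\bA_1 .
\end{align*}
Comparing the coefficients of $\mu$, $\partial\mu$ and $\partial\varpi$ gives
\[
sT_0=\mu(\lambda_2\xi^2+s\eta^2+\lambda_1\zeta^2)+\lambda_2(\partial\mu\,\partial I+\partial\varpi\,\partial J)-(\lambda_2\xi+\lambda_1\zeta)(\mathcal Lv)^1 .
\]
Moreover,
\begin{equation}\label{factor}
2I(\eta^2-\xi\zeta)-\bU_1\partial I=X(\lambda_1\eta+\lambda_2\zeta),
\end{equation}
whence
\[
2I\,T_1=X(\lambda_1\zeta+\lambda_2\eta)=J\eta^2+\eta(\lambda_1^2\zeta-\lambda_2^2\xi)-J\xi\zeta .
\]
To estimate $T_1$ we may assume $s=1$. Then $J\le\frac14$, $2I=1-2J$, and $\lambda_1^3+\lambda_2^3=1-3J\le\frac98(1-2J)^2$. With $\rho^2=\lambda_2\xi^2+\lambda_1\zeta^2$, the Cauchy--Schwarz inequality yields
\[
-T_1\le\tfrac12\rho^2+\tfrac3{\sqrt8}|\eta|\rho\le\tfrac78\rho^2+\tfrac34\eta^2 .
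\]
This proves the first inequality. The second follows from $\lambda_i/s\ge J/(4I)$.
\end{proof}

\section{Proof of Theorem \ref{MP}}

Put $R=I/J$, $b_1=\mu/\Phi''$, $b_2=\mu/H''$ and $\varrho=1+(b_1+b_2)/(2I)$. Thus $t+1/t=2N$ with $N=\varrho R>R$. In particular,
\begin{equation}\label{tsmall}
t\le J/I,\qquad t<\min\{\lambda_1/\lambda_2,\ \lambda_2/\lambda_1\}.
\end{equation}

\subsection{The Variation of $t$}
Parametrize a curve of either family by $R$, and let a prime denote $d/dR$ along it. As $R$ increases, $I$ increases and $J$ decreases, so $|J'|/J\le1/R$. By \eqref{struct}, neither $b_1/I$ nor $1/(IH'')$ increases. On both families $\mu'\le|\varpi'|/t\le2NH''|J'|$. Hence
\[
\varrho'\le\frac{\mu'}{2IH''}\le\frac{\varrho\,|J'|}{J}\le\frac\varrho R,\qquad\text{so}\qquad N'\le2\varrho .
\]
Now $-dt/dN=(1-t^2)/(2N^2-2)$ and $N^2-1\ge\varrho^2(R^2-1)$. Therefore
\begin{equation}\label{Theta}
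\Theta:=1-t^2+(R^2-1)\,t'\ \ge\ (1-t^2)(1-1/\varrho)\ >\ 0 .
\end{equation}

\subsection{Two Scalar Equations}
Since $\mathcal Lv=0$, formula \eqref{EL} gives
\begin{equation}\label{UVeq}
\mu\bU_1=(b_1+\lambda_1^2)\partial\mu+J\partial\varpi,\qquad\mu\bV_1=J\partial\mu+(b_2+\lambda_2^2)\partial\varpi .
\end{equation}
The definition of $t$ is made so that
\begin{align*}
\mu(\bU-t\bV)&=\big[(b_1-tJ)\,\mathrm{Id}+F^TF\big](\nabla\mu+t\nabla\varpi),\\
\mu(\bV-t\bU)&=\big[(b_2-tJ)\,\mathrm{Id}+(\cof F)^T\cof F\big](t\nabla\mu+\nabla\varpi).
\end{align*}
By \eqref{tsmall} both matrices are positive definite. Thus $\bU-t\bV=\mathcal A_+\nabla Z_+$ and $\bV-t\bU=\mathcal A_-\nabla Z_-$, with $\mathcal A_\pm$ smooth and positive definite.

Suppose $\partial Z_+=0$ at a point. Then $(\partial I,\partial J)$ is tangent to a $(+)$-curve. This gives $\partial t=t'\partial R=-t'\omega X/J^2$. It also gives $\partial I\,\partial J\le0$, hence $\xi\eta\le0$ by \eqref{kin}, and so $\eta X\ge0$. Since $\bU_1=t\bV_1$, there is a number $w$, of the same sign as $\eta$, with
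\[
\eta=(\lambda_1-t\lambda_2)w,\qquad\zeta=(\lambda_2-t\lambda_1)w .
\]
By \eqref{UV} and $\omega^2=I^2-J^2$, the corresponding summand of $\dv(\bU-t\bV)$ is
\[
2\eta(\eta+t\zeta)-2\xi(\zeta+t\eta)-\bV_1\partial t=2w\big[(1-t^2)X-\omega\,\partial t\big]=2wX\,\Theta\ge0 .
\]
If instead $\partial Z_-=0$, then $\eta=(\lambda_2-t\lambda_1)w$ and $\zeta=(\lambda_1-t\lambda_2)w$. The summand of $\dv(\bV-t\bU)$ is then
\[
2\xi(\eta+t\zeta)-2\eta(\zeta+t\eta)-\bU_1\partial t=-2wX\,\Theta\le0 .
\]

These computations are algebraic. After $\zeta$ is eliminated by \eqref{EL}, each summand is a quadratic form in $(\xi,\eta)$. It has a sign on the kernel of $\partial Z_\pm$, a linear form with positive coefficients. Hence, at every point of $\overline O$,
\[
\pm\dv(\mathcal A_\pm\nabla Z_\pm)\ge-C\,|D^2v|\,|\nabla Z_\pm| ,
\]
with $C$ depending on the range of $Dv$. The classical maximum principle completes the proof.\qed

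\section{Rotation and Mean Distortion}

For quasiconformal maps $\arg f_z$ is exponentially integrable \cite{AIPS2}. We need a bound that takes advantage of the \emph{mean} distortion. The method, holomorphic deformation combined with the area theorem, is that of \cite{AIPS1,AIPS2,AFGKK}.

\begin{lemma}\label{rotation}
Let $f$ be an orientation-preserving diffeomorphism defined near $\overline\D$. Let $K=(|f_z|+|f_{\bar z}|)/(|f_z|-|f_{\bar z}|)$, $K_*=\sup_\D K$ and $\overline K=\fint_\D K$. For each $n>2$ and a continuous branch of $\arg f_z$,
\[
\inf_{c\in\R}\ \fint_{\frac12\D}|\arg f_z-c|^2\le C_n\,\overline K\,K_*^{\,n/(n-1)} .
\]
\end{lemma}

\begin{proof}
By H\"older's inequality it suffices to find $c$ such that $\arg f_z-c$ has $\mathscr L^1$-norm $\lesssim\overline K$ and $\mathscr L^n$-norm $\lesssim K_*$ on $\frac12\D$.

Let $\nu$ be the Beltrami coefficient of $f$ multiplied by a cutoff that is supported in $\D$ and equals $1$ on $\frac34\D$. For $\re\tau>-1/(2K_*)$ set
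\[
\nu_\tau=\frac{\tau\nu}{1-|\nu|+\tau|\nu|},\qquad K_\tau=1+\frac{2\tau|\nu|}{1-|\nu|}.
\]
Then $\re K_\tau\ge\frac12$ and $1-|\nu_\tau|^2=4\re K_\tau/|K_\tau+1|^2$. The principal solutions $g^\tau$ with the Lipschitz coefficients $\nu_\tau$ are $\mathscr C^1$-diffeomorphisms depending holomorphically on $\tau$, and $|g^\tau(\D)|\le|\D|$; see \cite{AIM}. Define
\[
L(\tau,z)=\log\frac{2\,g^\tau_z(z)}{K_\tau(z)+1},\qquad L(0,z)=0 .
\]
The Jacobian of $g^\tau$ equals $e^{2\re L}\re K_\tau$. So $\fint_\D e^{2\re L}$ is at most $2$, and at most $1$ when $\re\tau\ge0$.

The map $\tau\mapsto\tau/(\tau+1/K_*)$ takes our half-plane onto $\D$, fixes $0$, and sends $1$ to $1-1/(K_*+1)$. Apply the Schwarz formula on the circle of radius $1-1/(2K_*+2)$. As $\re L(\cdot,z)$ has mean zero there, $|L(1,z)|$ is at most $CK_*$ times the mean of $(\re L)_+$. Minkowski's inequality gives $\|L(1,\cdot)\|_n\lesssim K_*$.

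By Jensen's inequality the harmonic function $u(\tau)=-\fint_\D\re L$ is nonnegative for $\re\tau\ge0$. The Beurling transform of a function supported in $\D$ has mean zero on $\D$. Hence $u(0)=0$ and, along the real axis, $u'(0)=\fint_\D|\nu|/(1-|\nu|)\le\overline K$. By Harnack's inequality $u(\tau)/\tau$ is nonincreasing for $\tau>0$, and $u\le3\tau\overline K$ on the disk with center $\tau$ and radius $\tau/2$. On that disk
\[
\fint_\D\big(e^{2\re L}-1-2\re L\big)\le6\tau\overline K,\qquad\text{so}\qquad\fint_\D|\re L|\lesssim(\tau\overline K)^{1/2}+\tau\overline K .
\]
Thus $\|\partial_\tau L(\tau,\cdot)\|_1\lesssim(\overline K/\tau)^{1/2}+\overline K$, and integration gives $\|L(1,\cdot)\|_1\lesssim\overline K$.

Finally $f=\varphi\circ g^1$ on $\frac34\D$ with $\varphi$ conformal. The condenser $\big(g^1(\frac34\D),g^1(\frac12\overline\D)\big)$ has capacity $\lesssim\overline K$. By Gr\"otzsch's theorem the hyperbolic diameter of $g^1(\frac12\overline\D)$ in $g^1(\frac34\D)$ is $\lesssim\overline K$. By Koebe's distortion theorem, so is the oscillation of $\arg\varphi'$ on this set.
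\end{proof}

\section{The A Priori Estimate}\label{sec:apriori}

\subsection{Approximating Energies}
Fix an even integer $m>\max\{p,4\}$. From now on
\begin{equation}\label{family}
\Phi(I)=(a+2I)^{p/2}-a^{p/2}+\varepsilon'I^{m/2},\qquad H(J)=(J+\varepsilon)^{-q}\quad(J>0),
\end{equation}
with $\varepsilon,\varepsilon'\in[0,1]$. If $\varepsilon>0$, we extend $H$ to a smooth convex function on $\R$ that is affine on $(-\infty,-1]$. Condition \eqref{struct} holds because $\Phi'$ is a sum of log-convex functions of $\log I$. Uniformly for bounded $a$,
\begin{equation}\label{sizes}
\begin{gathered}
I^{p/2}\le\Phi\le\mu I\lesssim\Phi\lesssim1+I^{m/2},\qquad I\Phi''\lesssim\mu,\qquad I\Phi''\gtrsim\mu\ \text{ if }I\ge1,\\
H\le-P\lesssim H,\qquad J^2H''\lesssim H .
\end{gathered}
\end{equation}

We shall add to $W$ a term $\Psi(v,Dv)$, where $\Psi=\delta\Psi_0$ and $\Psi_0\in\mathscr C_0^\infty(\R^2\times\GL)$. A solution of the Euler--Lagrange system of $W+\Psi$ satisfies $|\mathcal Lv|\le C(\Psi_0)\,\delta\,(1+|D^2v|)$. Moreover $\mathcal Lv=0$ wherever $Dv$ lies outside a fixed compact subset of $\GL$. Put $\mu_0=p(2I)^{p/2-1}\le\mu$. In view of \eqref{divB}, we may fix $\delta_0\in(0,1]$, independent of $a,\varepsilon,\varepsilon'$, such that for $0\le\delta\le\delta_0$
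\begin{equation}\label{small}
|D_F^2\Psi|+|F^{-1}D_F\Psi|\le\tfrac12\mu_0,\qquad\dv\bB\ge\tfrac1{16}Q-1\quad\text{where }J>0 .
\end{equation}
Such $\Psi$ will be called \emph{small}. If $\Psi$ is \emph{frozen}, that is, replaced by $\Psi(y_0,\cdot)$, the term $-1$ can be omitted.

\begin{proposition}\label{apriori}
Let $\Psi$ be small. Let $v$ be an orientation-preserving smooth diffeomorphism of a domain $\Omega$ onto a disk $B$, solving the Euler--Lagrange system of $W+\Psi$, with $|\Omega|+\int_\Omega W(Dv)\le M$. Assume that either
\[
\text{\rm(i)}\quad M^{-1}\le a\le M,\qquad\text{or}\qquad\text{\rm(ii)}\quad0\le a\le M\ \text{ and }\ \varepsilon=\varepsilon'=0 .
\]
Then $W(Dv)\le C(p,q,M,B,B',\Psi_0)$ on $v^{-1}(B')$, for every disk $B'\Subset B$.
\end{proposition}

The proof is a length-area argument. By Theorem \ref{MP} a large value of $W$ spreads along a continuum, while the energy confines it to a set of small area. This forces more oscillation than Lemma \ref{identity} allows.

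\subsection{Choice of a Point}
Since $p>2$, we can fix $\theta>1$ and $n>2$ with
\[
\theta\Big(1-\frac4m\Big)<1,\qquad\sigma:=2+\frac1q-\theta-\frac n{n-1}\Big(\frac{2\theta}p+\frac1q\Big)\in(0,1).
\]
Then fix $k$ with $4/k<\sigma/\theta$ and $2/k+2/p<1$. We regard functions on $\Omega$ also as functions of $y=v(x)$, so $dy=J\,dx$. Take a disk $B'\Subset B''\Subset B$, and let $y_0=v(x_0)$ maximize $\dist(y,\partial B'')^k(\Phi+|P|^\theta)$ over $B''$. Put
\[
r=\tfrac12\dist(y_0,\partial B''),\qquad T=(\Phi+|P|^\theta)(y_0),\qquad S=T^{1/\theta}.
\]
On $B_r=B(y_0,r)$ we have
\begin{equation}\label{sup}
\mu I\lesssim T,\qquad I\lesssim T^{2/p},\qquad|P|+J^2H''\lesssim S .
\end{equation}
It suffices to bound $r^kT$. Suppose it is large. Then $T$ is large and $1/r\le T^{1/k}$. Hence, as $T\to\infty$,
\begin{equation}\label{margins}
r^{-4}=o(S^\sigma),\qquad r^{-2}T^{2/p}=o(T).
\end{equation}
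Where $\Phi\gtrsim T$ or $|P|\gtrsim S$ the perturbation vanishes, and Theorem \ref{MP} applies.

\subsection{The Integral of $Q$}
We claim that
\begin{equation}\label{intQ}
\int_{v^{-1}(B_{r/4})}Q\,dx\lesssim r^{-2}S^{\,2+1/q-\sigma}.
\end{equation}
First observe that $|\partial P|/\lambda_1=\lambda_2|\partial\varpi|\lesssim\mu|D^2v|$. This follows from \eqref{EL} off the support of $\Psi$, and is trivial on it. By \eqref{divB},
\begin{equation}\label{gradP}
J\,|\nabla_yP|^2\lesssim\mu I\,Q .
\end{equation}
Let $\psi(y)$ be a cutoff supported in $B_{r/2}$ and equal to $1$ on $B_{r/4}$, so that $|\partial\psi|\lesssim\lambda_1/r$. Multiply the second inequality in \eqref{small} by $\psi^2$ and integrate by parts. The definition of $Q$ gives
\[
\lambda_1|\bA_1|+\lambda_1|\bU_1|/I\lesssim(Q/\mu)^{1/2}.
\]
Since $\int\mu I^2\,dx\lesssim T^{2/p}$ over $v^{-1}(B_r)$, Young's inequality leaves us with
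\[
\int\psi^2Q\,dx\lesssim r^{-2}T^{2/p}+\Big|\int P\,\bA\cdot\nabla\psi^2\,dx\Big| .
\]

In case (i) we have $\mu\gtrsim1$. The last term, treated in the same way, contributes $r^{-2}\int P^2/\mu\,dx\lesssim r^{-2}S$. This gives \eqref{intQ}.

In case (ii) we integrate by parts once more. By \eqref{gradP}, for any constant $c$ the last term equals
\[
\Big|\int(\alpha-c)\,dP\wedge d\psi^2\Big|\lesssim\Big(\int\psi^2Q\,dx\Big)^{1/2}\Big(T\fint_{B_{r/2}}|\alpha-c|^2\,dy\Big)^{1/2}.
\]
The inverse map $v^{-1}$ has rotation angle $-\alpha$ and distortion $K\le2I/J$. On $B_r$, therefore, $\overline K\lesssim r^{-2}\int I\,dx\lesssim r^{-2}$ and $K_*\lesssim T^{2/p}S^{1/q}$. Lemma \ref{rotation} and the definition of $\sigma$ give \eqref{intQ}.

\subsection{The Case $|P(y_0)|^\theta\ge T/2$}
Follow the $(-)$-curve from the state $(I,J)(y_0)$ to the diagonal. By \eqref{tsmall}, as long as $J\le1$,
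\[
dP=tJ\,|d\mu|\le\min\{I,1/I\}\,|d\mu| .
\]
By \eqref{sizes} the total increase of $P$ is $\lesssim1+\int_{I\ge1}I^{-2}|d\Phi|\lesssim T^{1-4/m}=o(S)$. Thus $J$ never reaches $1$, and $|P(Z_-(y_0))|>S/3$.

Define $c$ by $P(c)=-S/3$, and consider the component of $\{Z_-<c\}$ containing $y_0$. On it $J<c$, so $|P|>S/3$. By Theorem \ref{MP} it is not relatively compact in $B$. Hence it meets every circle about $y_0$ of radius less than $r/4$.

On the other hand, the set $\{|P|>S/4\}$ has $y$-area $\lesssim1/S=o(r^2)$. So at least half of the circles with radii in $(r/8,r/4)$ are not contained in it. Integrating over these circles, and using \eqref{gradP} and $J\lesssim S^{-1/q}$ on this set, we obtain
\[
rS\lesssim\int_{B_{r/4}\cap\{|P|>S/4\}}|\nabla_yP|\,dy\lesssim S^{-\frac1{2q}}\Big(\int_\Omega\mu I\,dx\Big)^{\frac12}\Big(\int_{v^{-1}(B_{r/4})}Q\,dx\Big)^{\frac12}.
\]
Together with \eqref{intQ} this gives $S^\sigma\lesssim r^{-4}$, contradicting \eqref{margins}.

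\subsection{The Case $\Phi(y_0)\ge T/2$}
On the way to the diagonal along the $(+)$-curve we have $I|d\mu|\le dP$. By \eqref{sizes}, $\Phi$ drops by $O(S)$, so $\Phi(Z_+(y_0))>T/3$. As before, Theorem \ref{MP} provides a connected set containing $x_0$, not relatively compact in $\Omega$, on which $\Phi\ge\Phi(Z_+)>T/3$.

We now work in the $x$-plane. By \eqref{sup} the disk $D$ with center $x_0$ and radius $\rho=c\,rT^{-1/p}$ lies in $v^{-1}(B_{r/4})$, if $c$ is small. Put
\[
\Lambda=2\mu I-\Phi+P,\qquad G=\{x\in D:\Lambda>T/10\}.
\]
On $G$ we have $\mu I\approx T$, so $|G|\lesssim1/T=o(\rho^2)$. Every circle about $x_0$ in $D$ contains a point where $\Lambda\ge\Phi+P>T/4$. The circle argument gives
\begin{equation}\label{lower}
\rho\,T\lesssim|G|^{1/2}\Big(\int_{\frac12D\cap\{\Lambda>T/5\}}|\nabla\Lambda|^2\,dx\Big)^{1/2}.
\end{equation}
We reach a contradiction by showing that the last integral is $O(T^2)$.

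On $G$ set $\varphi=\Phi''/\mu\lesssim1/I$ and
\[
\kappa=H''/\mu,\qquad\gamma=\kappa J^2/I\lesssim S/T,\qquad g=\sum\kappa\lambda_2^2(\partial J)^2 .
\]
We claim that, for large $T$,
\begin{gather}
\dv(\bU/I)\ge I^{-2}\big(\tfrac12g-C|\bU|^2\big),\label{A}\\
\nabla\Lambda\cdot\bU\ge\mu\big(\tfrac12|\bU|^2-C\gamma g\big),\qquad|\nabla\Lambda|^2\lesssim\mu^2\big(|\bU|^2+\gamma g\big).\label{B}
\end{gather}
By \eqref{UVeq}, $\bU_1=(1+\varphi\lambda_1^2)\partial I+\kappa J\partial J$. So the quantity $Y=(J/I)\partial I=\partial J-(\omega/I)X$ satisfies
\[
|Y|\le(J/I)|\bU_1|+\gamma|\partial J|,\qquad\text{and hence}\qquad|\partial J|\lesssim|X|+|\bU_1| .
\]
By \eqref{factor} and \eqref{EL},
\[
I^2\dv(\bU/I)=\sum\big[X(X-\varphi IY)-\kappa\lambda_2^2X\partial J\big].
\]
The first term in the bracket is at least $\frac12X^2-C\bU_1^2$. If $\lambda_2\le2\lambda_1$, then $\kappa\lambda_2^2\le3\gamma$. Both the second term and $\kappa\lambda_2^2(\partial J)^2$ are then $O(\gamma)(X^2+\bU_1^2)$. If $\lambda_2>2\lambda_1$, then $1\le-I/\omega\le\frac53$, and
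\[
-X\partial J=-\frac I\omega(\partial J-Y)\partial J\ge\tfrac12(\partial J)^2-C(J/I)^2\bU_1^2 .
\]
As $\kappa\lambda_2^2(J/I)^2\le2\gamma$, this proves \eqref{A}. Next,
\[
\partial\Lambda/\mu=(1+2\varphi I)\partial I+\kappa J\partial J=(1+b)\bU_1-b\,\kappa J\partial J,\qquad b=\frac{\varphi\lambda_2^2}{1+\varphi\lambda_1^2}\lesssim\frac{\lambda_2^2}I .
\]
Here $(b\kappa J\partial J)^2\lesssim\gamma g$, and \eqref{B} follows.

Let $\chi(\Lambda)=(\Lambda/T-1/10)_+^\ell$, with a large constant $\ell$. By \eqref{A} and \eqref{B}, on $G$,
\[
I^2\dv(\chi\bU/I)\ge\big(\tfrac12\chi'\mu I-C\chi\big)|\bU|^2+\big(\tfrac12\chi-C\chi'\mu I\gamma\big)g .
\]
We have $\chi/\chi'=(\Lambda-T/10)/\ell\lesssim T/\ell$. So the first coefficient is at least $\frac14\chi'\mu I$ when $\ell$ is large. Since $\mu I\gamma\lesssim S$, the second is at least $\frac14\chi'\mu I\gamma$ unless $\Lambda-T/10\lesssim\ell S$. In that exceptional case $\chi'S\le C_\ell(S/T)^\ell$. Also $g/I^2\lesssim Q$ on $G$. Therefore
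\[
\dv(\chi\bU/I)\ge\frac{\chi'\mu}{4I}\big(|\bU|^2+\gamma g\big)-C_\ell(S/T)^\ell Q\qquad\text{in }D .
\]
Test this with the square of a cutoff for $\frac12D\subset D$. Use \eqref{B}, the bound $\chi^2/\chi'\lesssim T$, and $\chi'\gtrsim1/T$ on $\{\Lambda>T/5\}$. The result is
\[
T^{-2}\int_{\frac12D\cap\{\Lambda>T/5\}}|\nabla\Lambda|^2\,dx\lesssim\rho^{-2}|G|+(S/T)^\ell\int_DQ\,dx .
\]
By \eqref{intQ} the right side is bounded, once $\ell$ has been fixed large enough. Now \eqref{lower} gives $\rho^2\lesssim|G|$, a contradiction. Proposition \ref{apriori} is proved.\qed

\section{Smoothness for the Approximating Energies}\label{sec:trunc}

\begin{proposition}\label{smooth}
Let $a,\varepsilon,\varepsilon'>0$ and let $\Psi$ be small. Every local $\W^{1,m}$-minimizer of $\int W(Dv)+\Psi(v,Dv)$ is smooth.
\end{proposition}

No sign is imposed on the Jacobian here. We use the continuity method along $W_\tau=\Phi+\tau H$, $0\le\tau\le1$.

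\subsection{A Liouville Theorem}

\begin{lemma}\label{liouville}
Let $\Psi$ be small and frozen. Let $v$ be a smooth entire solution of the Euler--Lagrange system of $W_\tau+\Psi$, with $Dv$ bounded. Assume that $a,\varepsilon>0$, or that $Dv$ stays in a compact subset of $\GL$. Then $v$ is affine.
\end{lemma}

\begin{proof}
It suffices to find a locally Lipschitz field $\mathbf N$ with $|\mathbf N|\lesssim|D^2v|$ and $\dv\mathbf N\gtrsim|D^2v|^2$ almost everywhere. Indeed, for standard cutoffs $\psi$ on large disks we then have
\[
\int\psi^2|D^2v|^2\lesssim\Big(\int_{\nabla\psi\ne0}\psi^2|D^2v|^2\Big)^{1/2}.
\]
This gives first $D^2v\in\mathscr L^2(\R^2)$, and then $D^2v=0$. Under the second assumption $\mathbf N=\bB$ will do.

Under the first, subtract from $H$ its tangent at $0$, which does not change the system. Then $P$ is $J^2$ times a smooth function, and $e\mu$ is $I$ times a smooth function. Hence
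\[
\widetilde\bB=\tfrac12(1+e)\mu\,\bU+\frac{P-e\mu|J|}{2(I+|J|)}\big(\bU+\operatorname{sgn}(J)\,\bV\big)
\]
is locally Lipschitz. On $\{J\ge0,\ F\ne0\}$ it equals $\bB$, and the proof of Lemma \ref{identity} is valid there. On $\{J<0\}$ it is the field $\bB$ of the reflected map, for the function $H(-J)$. On $\{F=0\}$ it vanishes almost everywhere. Thus $\dv\widetilde\bB\gtrsim|J|\,|D^2v|^2$ almost everywhere.

Let $\Sigma=D(W_\tau+\Psi)(Dv)$ and $\mathbf C=(\partial_k\Sigma)^T\partial_kv$, summed over $k$. Then $\dv\mathbf C=D^2(W_\tau+\Psi)(\partial_kF,\partial_kF)$. This is $\ge-C|D^2v|^2$ everywhere. It is $\gtrsim|D^2v|^2$ where $|J|$ is small, because $H'(0)=0$ and $a>0$. Take $\mathbf N=\widetilde\bB+c\,\mathbf C$ with small $c>0$.
\end{proof}

\begin{corollary}\label{C2}
In either setting of Lemma \ref{liouville}, smooth solutions have interior bounds on $D^2v$ that depend on the solution only through the range of $Dv$. The bounds are uniform over compact sets of the parameters. They persist if $\Psi$ is not frozen, and if a term $\Gamma(x):Dv$ with $\|\Gamma\|_{\mathscr C^2}\le1$ is added to the integrand.
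\end{corollary}

\begin{proof}
Otherwise, take a sequence of counterexamples. Rescale at the points where $|D^2v|$, weighted by the distance to the boundary of a fixed disk, is largest. The systems satisfy the Legendre--Hadamard condition uniformly. By Schauder estimates the rescaled maps subconverge in $\mathscr C^2_{\rm loc}$ to an entire solution of a frozen system with $|D^2v(0)|=1$. This contradicts the lemma.
\end{proof}

\subsection{A Brief Recollection of Partial Regularity}
Fix $a,\varepsilon,\varepsilon'>0$. Consider the integrands
\[
\mathcal G(x,y,F)=W_\tau(F)+\Psi(y,F)+\Gamma(x):F,\qquad\|\Gamma\|_{\mathscr C^2}\le1,
\]
where $\Psi$ is small and may be frozen. If $v$ minimizes $\mathcal G$, then $[v(x_0+rx)-v(x_0)]/(Lr)$ minimizes
\[
L^{-m}\mathcal G(x_0+rx,\ v(x_0)+Lry,\ LF),\qquad L\ge1,\quad0<r\le1 .
\]
These rescaled integrands lie between $c|F|^m-C$ and $C(1+|F|^m)$. Their Lipschitz constant in $(x,y)$ is at most $Cr(1+|F|)$. Each is $\varepsilon'I^{m/2}$ plus a polyconvex function. As $L\to\infty$ they tend to $\varepsilon'I^{m/2}$ locally uniformly, together with two $F$-derivatives, because $m>\max\{p,4\}$. We use three standard facts.

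\begin{itemize}
\item[(R1)] If such integrands converge, any sequence of their minimizers that is bounded in $\W^{1,m}(\D)$ subconverges strongly in $\W^{1,m}_{\rm loc}$ to a minimizer of the limit; see \cite{EG}.
\item[(R2)] Let $A$ range over a bounded set of matrices, with either $L$ bounded or $|A|\ge\frac12$. There are $\beta,\epsilon_0>0$ such that each minimizer with $r+\fint_\D|Dv-A|^m\le\epsilon_0$ satisfies $\|Dv-A\|_{\mathscr C^\beta(\frac12\D)}\le\frac18$. For autonomous integrands $r$ is unrestricted and is omitted from the condition.
\item[(R3)] Minimizers of $\int|Dv|^m$ satisfy interior $\mathscr C^{1,\beta}$ estimates \cite{Uhl}. In particular, entire Lipschitz minimizers are affine.
\end{itemize}

Statement (R2) is the excess decay theorem of \cite{Evans}, in the local form of \cite{AF}. Its constants depend on the bounds above, on the modulus of continuity of the second $F$-derivatives, and on the constant of strong quasiconvexity near $A$. All of these are uniform in the stated range.

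\subsection{Proof of Proposition \ref{smooth}}
\emph{Step 1. Minimizers of $\mathcal G$ are locally Lipschitz, uniformly in $\tau$ and $\Gamma$.} We follow Chipot and Evans \cite{CE}. Let $L(r)^m=\fint_{B(x_0,r)}|Dv|^m$. If $L(r)\ge L_0$ with $L_0$ large, then by (R1) the map rescaled with $L=L(r)$ is close to an $m$-harmonic map $w$. By (R3), $Dw$ is nearly constant on $\vartheta\D$ for a fixed small $\vartheta$.

If $|Dw(0)|\le\frac12$, then $L(\vartheta r)\le L(r)$. Otherwise, provided $r\le r_0$, (R2) gives $|Dv|\lesssim L(r)$ near $x_0$. Iterating over $r=\vartheta^jr_0$, we get $|Dv(x_0)|\lesssim L_0+L(r_0)$ at every Lebesgue point.

\smallskip
\emph{Step 2. Reduction.} Freeze $\Psi$ at a point. Call $\tau$ \emph{good} if all entire Lipschitz minimizers of $W_\tau+\Psi$ are affine. Suppose $\tau$ is good for every frozen value of the $\Psi$ occurring in $\mathcal G$. By Step 1 and (R1), blow-ups of a minimizer of $\mathcal G$ at any point subconverge strongly to affine maps. By (R2) and Schauder theory the minimizer is smooth.

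So it remains to prove that every $\tau$ is good. For $\tau=0$ the integrand is uniformly convex. Its planar Lipschitz minimizers are smooth \cite{Morrey}, and Lemma \ref{liouville} applies.

\smallskip
\emph{Step 3. The good set is open.} Let $\tau$ be good, let $\tau_j\to\tau$, and let $u_j$ be entire Lipschitz minimizers for $\tau_j$. Put $L_j=\max\{1,\|Du_j\|_\infty\}$ and $v_j=u_j/L_j$. We may assume that $L_j$ converges in $[1,\infty]$. By (R1), and by (R3) or the goodness of $\tau$, all limits of translates and dilates of the $v_j$ are affine. Hence the $\mathscr L^m$ mean oscillation of $Dv_j$ tends to zero, uniformly over all disks.

If $L_j$ is bounded, (R2) on arbitrarily large disks shows that $v_j$ is affine for large $j$. If $L_j\to\infty$, pick a Lebesgue point $x_j$ with $|Dv_j(x_j)|>\frac34$. By (R2), no mean of $Dv_j$ over a disk centered at $x_j$ has norm $\frac12$. By continuity all these means have norm in $(\frac12,1]$. Again (R2) shows that $v_j$ is affine.

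\smallskip
\emph{Step 4. The good set is closed.} Let $\tau_j\to\tau$ with $\tau_j$ good, and let $u$ be an entire Lipschitz minimizer for $\tau$. Take $\Gamma=\partial_k\Gamma_0$, where $\Gamma_0\in\mathscr C_0^\infty(\D,\R^{2\times2})$ and $\|\Gamma\|_{\mathscr C^2}\le1$. Let $v_j$ minimize $\int W_{\tau_j}+\Psi+\Gamma:Dv$ in $u+\W_0^{1,m}(2\D)$.

By Steps 1 and 2 and Corollary \ref{C2}, $|D^2v_j|\le C$ on $\D$, with $C$ independent of $j$ and $\Gamma$. Adding the minimality inequalities for $u$ and $v_j$ gives
\[
\int\partial_k\Gamma_0:Du\ \ge\ \int\partial_k\Gamma_0:Dv_j-C|\tau_j-\tau|\ \ge\ -C\|\Gamma_0\|_1-C|\tau_j-\tau| .
\]
Let $j\to\infty$. The resulting inequality is homogeneous in $\Gamma_0$, so $D^2u\in\mathscr L^\infty(\D)$. The same holds on every unit disk. Thus $u$ is smooth, and it is affine by Lemma \ref{liouville}.\qed

\section{A Rad\'o--Kneser--Choquet Lemma}\label{sec:RKC}

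The following is Kneser's argument, as used for elliptic equations in \cite{AN}. We arrange it so that no regularity of $\partial\Omega$ is needed.

\begin{lemma}\label{RKC}
Let $h\colon\X\to\Y$ be a monotone $\W^{1,p}_{\rm loc}$-map with $J_h>0$ almost everywhere. Let $B\Subset\Y$ be a disk and $\Omega=h^{-1}(B)$. Suppose $v\in h+\W_0^{1,p}(\Omega)$ is smooth in $\Omega$. Suppose also that its two components solve one and the same homogeneous linear elliptic equation of second order, with smooth coefficients and no zero-order term. Then $v$ is an orientation-preserving diffeomorphism of $\Omega$ onto $B$.
\end{lemma}

\begin{proof}
Extend $v$ by $h$. The extension is continuous because $p>2$, and $v(\partial\Omega)=\partial B$. The strong maximum principle gives $v(\Omega)\subset B$.

Fix $x_0\in\Omega$ and a nonconstant affine function $l$ with $l(v(x_0))=0$. Take a concentric disk $B\Subset B^*\Subset\Y$. The sets $(B^*\setminus B)\cap\{\pm l>0\}$ are connected, hence so are their preimages under $h$. By the maximum principle, the closure of each component of $\Omega\cap\{\pm l\circ v>0\}$ meets the corresponding preimage. Thus both open sets $O_\pm=h^{-1}(B^*)\cap\{\pm l\circ v>0\}$ are connected.

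Suppose $\nabla(l\circ v)(x_0)=0$. By the Hartman--Wintner theorem \cite{HW}, at least four sectors at $x_0$ belong alternately to $O_+$ and $O_-$. An arc in $O_+$ joining two of them closes up, through $x_0$, to a Jordan curve that separates $O_-$. This is impossible. Hence $v\colon\Omega\to B$ is a proper local diffeomorphism of a domain onto a disk, and so a diffeomorphism. It preserves orientation since $\int_\Omega J_v=\int_\Omega J_h>0$.
\end{proof}

The lemma applies to the minimizers of Proposition \ref{smooth}. Indeed, $\cof Dv$ is divergence free, and
\[
DW+D_F\Psi-H'(0)\cof F=F\Big[\mu\,\mathrm{Id}+\frac{H'(J)-H'(0)}J(\cof F)^T\cof F+F^{-1}D_F\Psi\Big].
\]
The matrix in brackets is smooth, and its symmetric part is positive definite by \eqref{small}. The remaining term $D_y\Psi=F\,(F^{-1}D_y\Psi)$ is a first-order term common to both components.

\section{Proof of Theorem \ref{main}}\label{sec:proof}

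Fix a disk $B\Subset\Y$, let $\Omega=h^{-1}(B)$, and write $\E^\Psi[v]=\E_\Omega[v]+\int_\Omega\Psi(v,Dv)$. Maps in $h+\W_0^{1,p}(\Omega)$ are extended by $h$.

\subsection{Smooth Competitors}

\begin{lemma}\label{competitor}
For every small $\Psi=\delta\Psi_0$ there is a monotone $v\in h+\W_0^{1,p}(\Omega)$ with $\E^\Psi[v]\le\E^\Psi[h]$, such that $v\colon v^{-1}(B)\to B$ is a smooth diffeomorphism solving the Euler--Lagrange system of $\E^\Psi$. On compact subsets of $B$, all derivatives of its inverse $f$, as well as $1/J_f$, are bounded independently of $\delta$.
\end{lemma}

\begin{proof}
Assume first that $a>0$. Let $w$ minimize $\int(1+|Dw|^2)^{p/2}$ in $h+\W_0^{1,p}(\Omega)$. It is smooth \cite{Uhl}, and by Lemma \ref{RKC} it is a diffeomorphism of $\Omega$ onto $B$.

Given $\varepsilon>0$, let $\E^\Psi_\varepsilon\le\E^\Psi$ be the functional with $J^{-q}$ replaced by the $H$ of \eqref{family}. It is continuous on $\W^{1,p}$. So there is $\varphi\in\mathscr C_0^\infty(\Omega,\R^2)$ with $\E^\Psi_\varepsilon[w+\varphi]\le\E^\Psi[h]+\varepsilon$. Choose a concentric disk $B_\varepsilon\Subset B$, with radius within $\varepsilon$ of that of $B$, such that $\Omega_\varepsilon=w^{-1}(B_\varepsilon)$ contains the support of $\varphi$. Choose $\varepsilon'\in(0,\varepsilon)$ with $\varepsilon'\int_{\Omega_\varepsilon}|D(w+\varphi)|^m\le\varepsilon$.

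Let $v_\varepsilon$ minimize $\int W+\Psi$ in $w+\W_0^{1,m}(\Omega_\varepsilon)$, and extend it by $w$. Then
\[
\E_\varepsilon^\Psi[v_\varepsilon]\le\E^\Psi[h]+2\varepsilon .
\]
By Proposition \ref{smooth} and Lemma \ref{RKC}, applied with $w$ in place of $h$, the map $v_\varepsilon$ is a diffeomorphism of $\Omega_\varepsilon$ onto $B_\varepsilon$. In particular its extension is monotone.

Proposition \ref{apriori}(i) bounds $I$ and $1/(J+\varepsilon)$ over compact subsets of $B$. For small $\varepsilon$ this confines $Dv_\varepsilon$ there to a compact subset of $\GL$. Corollary \ref{C2} and Schauder estimates then bound all derivatives. Along a subsequence, $v_\varepsilon\to v$ uniformly and weakly in $\W^{1,p}(\Omega)$, and $v_\varepsilon^{-1}\to f$ in $\mathscr C^\infty_{\rm loc}(B)$.

It follows that $v\circ f=\mathrm{id}$ and $f(B)=v^{-1}(B)$, and the Euler--Lagrange system passes to the limit. The map $v$ is monotone, being a uniform limit of monotone maps of $h^{-1}(\overline B)$ onto $\overline B$; see \cite{Why}. For fixed $\varepsilon_0>0$ the functional $\E^\Psi_{\varepsilon_0}$ is polyconvex, so $\E^\Psi_{\varepsilon_0}[v]\le\E^\Psi[h]$. As $J_v\ge0$, monotone convergence gives $\E^\Psi[v]\le\E^\Psi[h]$.

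If $a=0$, take the maps just constructed for a sequence $a_j\downarrow0$. Pass to the limit in the same way, now using Proposition \ref{apriori}(ii).
\end{proof}

\subsection{Duality}
Let $B'=\frac12B$ and $\Psi_0\in\mathscr C_0^\infty(B'\times\GL)$. Let $v_\delta$, with inverse $f_\delta$, be given by Lemma \ref{competitor}. Since $h$ is minimal, $\E_\Omega[h]\le\E_\Omega[v_\delta]$. Therefore
\[
\int\Psi_0(v_\delta,Dv_\delta)\,dx\le\int\Psi_0(h,Dh)\,dx .
\]
As $\delta\to0$, a subsequence of $f_\delta$ converges in $\mathscr C^\infty_{\rm loc}(B)$ to a diffeomorphism $f_0$ onto its image. The inverse $v_0$ satisfies
\begin{equation}\label{dual}
\int\Psi_0(v_0,Dv_0)\,dx\le\int\Psi_0(h,Dh)\,dx .
\end{equation}
Now $v_0$ solves the \emph{unperturbed} system. Its domain has area at most $|\Omega|$, and its energy is at most $\E_\Omega[h]$. So Proposition \ref{apriori}(ii) and Corollary \ref{C2} provide a compact set $\mathcal K\subset\GL$ and a constant $C$, both \emph{independent of $\Psi_0$}, with
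\[
Dv_0\in\mathcal K\quad\text{on }f_0(B'),\qquad|D^2f_0|\le C\quad\text{on }B' .
\]

First take any $\Psi_0\le0$ supported in $B'\times(\GL\setminus\mathcal K)$. The left side of \eqref{dual} vanishes, so the right side does too. As $J_h>0$ almost everywhere, we conclude that $Dh\in\mathcal K$ almost everywhere on $h^{-1}(B')$. There $h$ is quasiregular and nonconstant, hence discrete. Its fibers are connected, so it is a homeomorphism onto $B'$, with Lipschitz inverse.

Next take $\Gamma_0\in\mathscr C_0^\infty(B',\R^{2\times2})$, and choose $\Psi_0$ so that
\[
\Psi_0(y,F)=(\det F)\;\partial_k\Gamma_0(y):F^{-1}\qquad\text{for }F\in\mathcal K .
\]
After a change of variables, \eqref{dual} reads
\[
\int\partial_k\Gamma_0:D(h^{-1})\,dy\ \ge\ \int\partial_k\Gamma_0:Df_0\,dy\ \ge\ -C\|\Gamma_0\|_1 .
\]
Hence $h^{-1}\in\mathscr C^{1,1}(B')$.

Since $B$ was arbitrary, $h$ is a $\mathscr C^{1,1}_{\rm loc}$-diffeomorphism of $\X$ onto $\Y$. Small outer variations of $h$ are now diffeomorphisms of locally finite energy, so the Euler--Lagrange system holds. This system is strongly elliptic and analytic on $\GL$. Therefore $h$ is real-analytic \cite{Morrey}. The estimate in Theorem \ref{main} is Proposition \ref{apriori}(ii) applied to $h$; the energy controls $|\Omega|$ because the integrand of \eqref{energy} has a positive lower bound.\qed

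\subsection{Proof of Corollary \ref{cor}}
In both problems $h(\overline\X)=\overline\Y$, and the fibers over $\Y$ are continua contained in $\X$. For the displacement problem this is \cite[Theorem 1]{Ball81}. For the frictionless problem it holds because $h$ is monotone and a uniform limit of homeomorphisms \cite{IOPR}. Thus $h\colon h^{-1}(\Y)\to\Y$ is monotone. Its monotone competitors are admissible in either problem, so Theorem \ref{main} applies. The set $h^{-1}(\partial\Y)$ is null, since $|\partial\Y|=0$ and $J_h>0$ almost everywhere.

If $\frac2p+\frac1q\le1$, then $|Dh|^2/J_h\in\mathscr L^1(\X)$ by H\"older's inequality. By the theorem of Iwaniec and \v Sver\'ak \cite{IS}, $h$ is open. Hence $h(\X)\subset\Y$.\qed

\end{document}
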